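\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amssymb,enumitem,hyperref}
\setlist[enumerate]{label=$\mathrm{(\alph*)}$,leftmargin=8mm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem-A}{Theorem A}
\newtheorem*{theorem-B}{Theorem B}
\newtheorem*{theorem-C}{Theorem C}
\numberwithin{equation}{section}

\def\k{\mathrm{k}}
\def\Db{\mathrm{D}^{\mathrm b}}
\def\E{\mathrm{E}}
\def\bbG{\mathbb{G}}\def\bbN{\mathbb{N}}\def\bbP{\mathbb{P}}\def\bbZ{\mathbb{Z}}
\def\calC{\mathcal{C}}\def\calD{\mathcal{D}}\def\calH{\mathcal{H}}\def\calK{\mathcal{K}}
\def\calN{\mathcal{N}}\def\calO{\mathcal{O}}\def\calP{\mathcal{P}}\def\calS{\mathcal{S}}
\def\calT{\mathcal{T}}
\def\frakb{\mathfrak{b}}\def\frakg{\mathfrak{g}}\def\frakh{\mathfrak{h}}
\def\frakn{\mathfrak{n}}\def\frakp{\mathfrak{p}}\def\frakS{\mathfrak{S}}
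\def\bfe{\mathbf{e}}\def\bfi{\mathbf{i}}\def\bfn{\mathbf{n}}
\def\bfQ{\mathbf{Q}}\def\bfV{\mathbf{V}}\def\bfZ{\mathbf{Z}}
\def\Coh{\mathcal{C}oh}\def\PCoh{\mathcal{PC}oh}
\def\op{\mathrm{op}}\def\gen{\mathrm{gen}}\def\Gr{\mathrm{Gr}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\For}{For}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\step}[2]{\par\smallskip\noindent{\bf Step #1 :} \emph{#2}\par\smallskip}

\title[Coherent categorification : the simply laced case]
{Coherent categorification of quantum loop algebras : monoidality and the simply laced case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each quiver of type $ADE$ we construct a monoidal equivalence between a derived category of modules over the affine quiver-Hecke algebra and a convolution category of equivariant coherent sheaves, which is a Koszul dual model for the preprojective Hall category. In type $A_1$ this proves a conjecture of Shan, Varagnolo and Vasserot, and gives a monoidal version of their equivalence with perverse coherent sheaves on the nilpotent cone. We deduce their conjecture that the coherent Satake category of $GL_N$ is a localization of a category of modules over the quiver-Hecke algebra of type $A_1^{(1)}$.
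\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results of the paper}
Let $\bfQ$ be a quiver of type $ADE$ with vertex set $I$, and let $\bfQ^{(1)}$ be the corresponding affine quiver. Each of the two presentations of the quantum loop algebra has its own categorification. The Chevalley generators lead to modules over the quiver-Hecke algebra of $\bfQ^{(1)}$. The loop generators lead to convolution of coherent sheaves. Let $\calD$ be the monoidal category of finitely generated graded quiver-Hecke modules whose composition factors are labelled by Kostant partitions into roots $\alpha+n\delta$, with $\alpha$ a positive root of $\bfQ$ and $n\geqslant0$.

For $\bfQ=A_1$, Shan, Varagnolo and Vasserot \cite{SVV} conjectured that $\Db(\calD)$ is monoidally equivalent to a category of equivariant coherent sheaves on the Lie algebras $\mathfrak{gl}_r$. They proved that a finite length subcategory $\calD^\sharp\subset\calD$ is equivalent, as an Abelian category, to a category of perverse coherent sheaves on the nilpotent cones. They left open the monoidality, the extension from $\calD^\sharp$ to $\calD$, and the case of the other quivers. We address these three questions together.

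Write $I=I_+\sqcup I_-$ so that each edge joins $I_+$ to $I_-$. For $v\in\bbN^I$ let $V=\bigoplus_iV_i$ be a superspace with $\dim V_i=v_i$, where $V_i$ is even for $i\in I_+$ and odd for $i\in I_-$. Consider the superalgebra
\begin{equation}\label{eq:p}
\frakp_v=\frakg_v\oplus\bigoplus_{i\in I_+,\ j\in I_-,\ i\sim j}\Hom(V_i,V_j),\qquad
\frakg_v=\bigoplus_i\End(V_i),
\end{equation}
where $i\sim j$ means that $i,j$ are adjacent. Let $P_v$ and $G_v$ be the supergroup of units of $\frakp_v$ and the group of units of $\frakg_v$. A superscript $c$ denotes the product with the group $\bbG_m$ of dilations. Convolution makes
$$\calH=\bigoplus_v\Db\Coh([\frakp_v/P_v^c])$$
a monoidal category. Let $\calH_+$ be the thick monoidal subcategory generated by the line bundles $V_i^{\otimes n}\otimes\calO$, with $v=\alpha_i$ and $n\geqslant0$. We construct a monoidal endofunctor of $\calD$ which is fully faithful on $\Db(\calD)$. Inverting it gives a category $\calD^\infty\supset\calD$. Our main result is Theorem \ref{thm:main}.

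\begin{theorem-A}
There is an equivalence of graded triangulated monoidal categories
$$\E:\Db(\calD^\infty)\to\calH,$$
which restricts to an equivalence $\Db(\calD)\to\calH_+$. The modules of finite length correspond to the objects whose underlying complex on $[\frakg_v/G_v^c]$ is perverse with nilpotent support.
\end{theorem-A}

If $\bfQ=A_1$, then $\frakp_v=\mathfrak{gl}_r$ has no odd part. In the notation of \cite{SVV} we obtain the following, see Theorem \ref{thm:A1}.

\begin{theorem-B}
Let $\bfQ=A_1$. There is an equivalence of graded triangulated monoidal categories
$$\E:(\Db(\calD),\circ)\to(\Db\Coh([\frakg/G^c])_{\Lambda^+},\circ^\op).$$
It restricts to an equivalence of graded Abelian monoidal categories
$$\E^\sharp:(\calD^\sharp,\circ)\to(\PCoh([\calN/G^c])_{\Lambda^+},\circ^\op).$$
\end{theorem-B}

The first assertion is \cite[conj.~A]{SVV}. The second is the monoidal form of \cite[thm.~B]{SVV}. Now let $w=(s_0s_1)^N$. By \cite[\S6.4]{SVV}, the monoidal equivalence $\E^\sharp$ gives a faithful functor $\widetilde\Psi_w$ from a localized category $\widetilde\calD^\sharp_w$ to the coherent Satake category of $GL_N$ studied by Cautis and Williams \cite{CW}. Theorem \ref{thm:satake} proves \cite[conj.~C]{SVV} for this functor.

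\begin{theorem-C}
With both sides graded by $\frac12\bbZ$, the functor
$$\widetilde\Psi_w:\widetilde\calD^\sharp_w\to\PCoh([\Gr/G_N^c(\calO)])$$
is a graded monoidal equivalence.
\end{theorem-C}

The proof of Theorem A goes as follows. The imaginary modules of the quiver-Hecke algebra act on $\calD$ by exact functors which satisfy a Leibniz rule. We call them Hecke functors. They assemble into an action of $\Rep(P_v^c)$. Applying this action to one projective module defines a functor $\Theta$ in the direction opposite to $\E$. Away from the discriminant $\Theta$ is monoidal by construction. What remains is to compare lattices, and this reduces to two computations in rank two.

\subsection{Background and perspectives}
Orient $\bfQ$ from $I_+$ to $I_-$. The odd part of $\frakp_v$ is then the space $X_v$ of representations of $\bfQ$. An equivariant sheaf on $\frakp_v$ carries an action of the linear functions $\frakg_v^*\oplus X_v^*$ and of the odd part $X_v$ of the Lie superalgebra of $P_v$. The only nonzero bracket among these operators is the moment map $X_v\otimes X_v^*\to\frakg_v^*$. So such a sheaf is a $G_v^c$-equivariant module over the Lie superalgebra $T^*X_v\oplus\frakg_v^*$. As explained in \cite[\S1.2]{SVV}, the Chevalley-Eilenberg complex of this Lie superalgebra is the ring of functions on the derived stack of modules over the preprojective algebra. In this sense $\calH$ is Koszul dual to the preprojective Hall category, and Theorem A has the form that \cite[conj.~A]{SVV} has for $A_1$.

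We point out three limits of the paper. We work with $\calH$ throughout, and do not compare its product with the product of the preprojective model across Koszul duality. We use characteristic zero. Finally, our $\E^\sharp$ has the same effect on simple and proper standard objects as the functor of \cite{SVV}, up to the normalization of gradings, but we do not prove that the two functors are isomorphic.

\subsection{Relation to previous works}
On Grothendieck groups Theorem A reflects Beck's comparison of the two presentations \cite{Be}. The K-theoretic Hall algebra was identified with a half of the quantum loop algebra in \cite{VV}. The dual canonical basis of type $A_1^{(1)}$ was matched with the simple objects of the coherent Satake category in \cite{CW}, \cite{FF}. Cautis \cite{Ca} attached to every quiver an Abelian Hall category, defined by a perversity condition similar to the one in Theorem A. He suggested using its $R$-matrices to construct functors from quiver-Hecke modules. The only earlier equivalence of this kind that we know of is the one in \cite{SVV}.

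On the algebraic side we rely on the stratification of affine quiver-Hecke algebras \cite{K1}, \cite{Mc}, \cite{KM1}, on the description of the imaginary strata \cite{KM2}, and on the localization theory of \cite{KKOP}. Several ideas are borrowed. Exact functors defined as cokernels of $R$-matrices appear in \cite{KK}. Functors out of coherent sheaves are built from a tensor action and a tautological endomorphism in \cite{ArkB}. Categories are compared through lattices in a common generic fiber in \cite{AJS}.

\subsection{Convention}
The field $\k$ is algebraically closed of characteristic zero. All modules and functors are graded. The functor $q$ raises degrees by one, and a \emph{shift} is a power of $q$. The symbols $\Hom$ and $\Ext$ include all degrees. A subcategory generated by some objects contains their shifts. Derived categories carry their usual enhancements. References to \cite{SVV} follow the numbering of the arXiv version.

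\section{Quiver-Hecke algebras}

\subsection{The category $\calD$}
The vertex set of $\bfQ^{(1)}$ is $I\sqcup\{0\}$, and the null root is $\delta=\alpha_0+\sum_{i\in I}m_i\alpha_i$. We write an element of the root lattice as $\beta=v+n\delta$ with $v=\sum_{i\in I}v_i\alpha_i$. Its \emph{rank} is $|\beta|=\sum_iv_i$. Let $\Phi_>$ be the set of positive roots of positive rank.

Let $R_\beta$ be the quiver-Hecke algebra, with generators $1_\nu$, $x_a$, $\tau_a$ and parameters $Q_{ij}(x,x')=(-1)^{h_{ij}}(x-x')^{h_{ij}+h_{ji}}$ for $i\neq j$. Here $h_{ij}$ is the number of arrows $i\to j$. The orientation does not affect the module category or its induction product $\circ$. A \emph{word} of a module $X$ is a sequence $\nu$ with $1_\nu X\neq0$. The \emph{affinization} $X[z]$ is the module $X\otimes\k[z]$ on which $x_a$ acts as $x_a+z$.

Let $\calD_\beta$ be the category of finitely generated $R_\beta$-modules such that each nonempty prefix of each word has positive rank. Set $\calD(v)=\bigoplus_n\calD_{v+n\delta}$ and $\calD=\bigoplus_v\calD(v)$. This is a Serre subcategory which is stable under $\circ$.

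Call a convex preorder \emph{adapted} if $\Phi_>$ is the set of roots smaller than $\delta$. Let $\rho,h$ be generic linear forms such that $\rho(\delta)=0$, $\rho(\alpha_i)>0$ for $i\in I$, and $h>0$ on positive roots. Ordering the roots by $-\rho/h$ gives an adapted preorder. Given such a preorder, let $L(\gamma)$ and $\Delta(\gamma)$ be the cuspidal module and the root module of $\gamma\in\Phi_>$. The weights of the prefixes of $L(\gamma)$ are sums of roots $\leqslant\gamma$. Hence the simple modules in $\calD$ are those labelled by the weakly decreasing tuples $\pi=(\gamma_1,\dots,\gamma_s)$ in $\Phi_>$. Set
$$\Delta_\pi=\Delta(\gamma_1)\circ\cdots\circ\Delta(\gamma_s),\qquad
\nabla_\pi=L(\gamma_s)\circ\cdots\circ L(\gamma_1).$$
The following facts are proved in \cite{Mc}, \cite{KM1}, \cite{K2}. See also \cite[\S2.4]{SVV}.

\begin{proposition}\label{prop:strat}
Fix an adapted preorder.
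\begin{enumerate}
\item $\calD_\beta$ is a polynomial highest weight category of finite global dimension. The module $\Delta_\pi$ is a sum of shifts of a standard module, and $\nabla_\pi$ is a shift of a proper costandard module. In particular $\Ext^k(\Delta_\pi,\nabla_{\pi'})=0$ unless $k=0$ and $\pi=\pi'$. The dimension of $\Hom(\Delta_\pi,\nabla_\pi)$ is the product of the factorials of the multiplicities in $\pi$, and a nonzero homogeneous map has simple image.
\item $\Delta(\gamma)=L(\gamma)[z]$ and $\End(\Delta(\gamma))=\k[z]$.
\item If $\gamma'>\gamma''$ in $\Phi_>$ is a minimal pair for $\gamma$, there is an exact sequence
$$0\to q\,\Delta(\gamma')\circ\Delta(\gamma'')\to\Delta(\gamma'')\circ\Delta(\gamma')\to\Delta(\gamma)\to0.$$
Its first map is the only one of its degree, up to a scalar.\qed
\end{enumerate}
\end{proposition}

A minimal pair is a decomposition $\gamma=\gamma'+\gamma''$ into roots with no other such decomposition nested in it. A root in $\Phi_>$ of rank $>1$ is a sum of two roots in $\Phi_>$, so it has a minimal pair in $\Phi_>$.

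The category $\calD_{\alpha_i+n\delta}$ is equivalent to the category of finitely generated $\k[z]$-modules. So $\Delta(\alpha_i+n\delta)$ does not depend on the adapted preorder. A \emph{monomial} is a product of $r$ such modules, up to shift. It is free of finite rank over $A=\k[z_1,\dots,z_r]$, where $z_a$ acts on the $a$-th factor. Its quotient by all $z_a$ is a \emph{reduced monomial}.

For $i\in I$ we define central elements of $R_\beta$ by
$$\chi_i(t)1_\nu=\prod_{\nu_a=i}(t-x_a)\prod_{\nu_a=0}(t-x_a)^{-m_i}1_\nu,\qquad
\chi_i(t)=t^{v_i}-u_it^{v_i-1}+\cdots.$$
The series $\chi_i$ is multiplicative under $\circ$. It acts on $\Delta(\alpha_j+n\delta)$ as $t-z$ if $j=i$ and as $1$ otherwise. Let $A_v$ be the polynomial ring in the coefficients of a family of monic polynomials of degrees $v_i$. It acts on $\calD(v)$ through the polynomial parts of the $\chi_i$. On a monomial it acts as the ring of invariants of $\frakS_v=\prod_i\frakS_{v_i}$ in $A$.

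\begin{lemma}\label{lem:gen}
The monomials generate $\Db(\calD)$ as a thick subcategory. Each module in $\calD(v)$ is finitely generated over $A_v$. Each simple module is a quotient of a reduced monomial and a submodule of a reduced monomial.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:strat}(c) and induction on the rank, $\Delta(\gamma)$ is a quotient of a monomial and lies in the triangulated category generated by monomials. The same then holds for $\Delta_\pi$. This gives the first two claims. It also shows that a simple module $L$ is a quotient of a monomial $X$. The $z_a$ act nilpotently on $\Hom(X,L)$, so $L$ is a quotient of a reduced monomial. The dual of a reduced monomial is a reduced monomial, and $L$ is self-dual up to shift.
\end{proof}

\subsection{Imaginary modules}\label{sec:imag}
We use the results of \cite{K1}, \cite{KM2} after reversing all words. The simple cuspidal modules of weight $\delta$ are the modules $L_i$, $i\in I$. Each word of $L_i$ begins with $i$ and ends with $0$, and its proper nonempty prefixes have positive rank \cite[\S5]{K1}. By \cite[\S6]{K1}, for $\gamma=\alpha_i+n\delta$ we have in the Grothendieck group
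\begin{equation}\label{eq:comm}
[L(\gamma)\circ L_i]-[L_i\circ L(\gamma)]=(q^{-1}-q)\,[L(\gamma+\delta)].
\end{equation}

The zigzag algebra $\bfZ$ has a basis made of idempotents $1_i$, arrows $a_{ji}$ from $i$ to $j$ of degree 1 for $i\sim j$, and elements $c_i$ of degree 2. We have $a_{ij}a_{ji}=c_i$, and the other products of basis elements of positive degree vanish. Let $S_i$ be the simple $\bfZ$-module at $i$, and let $U_i$ be its projective cover. The affine zigzag algebra $\bfZ_n$ is the space $\k[y_1,\dots,y_n]\otimes(\bfZ^{\otimes n}\rtimes\frakS_n)$. Both factors are subalgebras, the $y_l$ commute with $\bfZ^{\otimes n}$, the transposition $s_k$ commutes with $y_l$ for $l\neq k,k+1$, and
\begin{equation}\label{eq:zig}
s_ky_k-y_{k+1}s_k=\lambda\,\Omega_{k,k+1},\qquad
\Omega=\sum_i(1_i\otimes c_i+c_i\otimes1_i)+\sum_{i\sim j}a_{ij}\otimes a_{ji}.
\end{equation}
The scalar $\lambda\neq0$ allows us to rescale the $y_l$, or to change the sign of all $s_k$.

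\begin{theorem}[{\cite[thm.~A]{KM2}}]\label{thm:KM}
Let $\Delta_\delta$ be the sum of the projective covers of the $L_i$ among cuspidal modules. Then $\Delta_\delta^{\circ n}$ is a projective generator of the category of semicuspidal modules of weight $n\delta$, and $\End(\Delta_\delta^{\circ n})^\op=\bfZ_n$. Here $y_k$ and the $k$-th copy of $\bfZ$ act on the $k$-th factor, and $s_k$ acts by a fixed operator $s$ on the factors $k,k+1$.\qed
\end{theorem}

For a finite dimensional $\bfZ$-module $M$, set $\widehat M=\Delta_\delta\otimes_\bfZ M$. It has an endomorphism $y$. The module $L_i[z]$ corresponds to a quotient of $U_i[y]$ of graded dimension $1/(1-q^2)$ whose composition factors are shifts of $S_i$. The only such quotient is $S_i[y]$. Thus $\widehat S_i=L_i[z]$.

Let $B$ be the quotient of $\bfZ$ by the $c_i$ and the arrows from $I_-$ to $I_+$. The center of $B[y]$ is $\k[y]$. So the center of $R_\delta$ acts on $\widehat M$, for all $B$-modules $M$, through one homomorphism to $\k[y]$. We rescale $y$ so that this homomorphism is $x_a\mapsto y$. Then each $\chi_i$ acts as $1$.

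Let $\calS$ be the direct sum over $n$ of the categories of finite dimensional $B^{\otimes n}\rtimes\frakS_n$-modules. It is a symmetric monoidal category for the induction product $\circ$. The element $\Omega$ vanishes in $B\otimes B$, so $N[y_1,\dots,y_n]$ is a $\bfZ_n$-module for $N\in\calS$. By Theorem \ref{thm:KM}, the functor
$$N\mapsto\widehat N=\Delta_\delta^{\circ n}\otimes_{\bfZ_n}N[y_1,\dots,y_n]$$
is exact and monoidal.

\section{Hecke functors}

\subsection{The Leibniz rule}
Let $X\in\calD_\beta$. Let $N$ be an object of $\calS$ or a $\bfZ$-module, with $\widehat N$ of weight $n\delta$. We define $X\star N$ to be the largest quotient of $X\circ\widehat N$ which lies in $\calD$. It is obtained by killing the word spaces which have a nonempty prefix of rank $\leqslant0$. Hence $(X\star N)\star N'$ is the largest quotient of $X\circ\widehat N\circ\widehat N'$ in $\calD$. So $\star$ is a right action of $\calS$ on $\calD(v)$, and this action is $A_v$-linear.

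The prefixes of $\widehat N$ have rank $\geqslant0$. The Mackey formula gives
\begin{equation}\label{eq:res}
\Res_{n\delta,\beta}(\widehat N\circ X)=\widehat N\boxtimes X=\Res_{n\delta,\beta}(X\circ\widehat N).
\end{equation}
By adjunction we get a homomorphism of degree 0
$$R_{N,X}:\widehat N\circ X\to X\circ\widehat N,\qquad m\otimes x\mapsto\tau_w(x\otimes m),$$
where $w$ exchanges the two blocks. It is natural and multiplicative in $N$ and in $X$.

\begin{lemma}\label{lem:exact}
For each $\bfZ$-module $M$, the map $R_{M,X}$ is injective with cokernel $X\star M$. The functor $X\star N$ is exact in $X$ and in $N$, both for $\bfZ$-modules $N$ and for $N\in\calS$.
\end{lemma}

\begin{proof}
A nonempty prefix of $X\circ\widehat M$ of rank $\leqslant0$ has weight $\delta$. Thus \eqref{eq:res} identifies the cokernel. For injectivity we may assume that $\widehat M=L_i[y]$. The intertwiners of \cite[\S1.3]{KKK} give maps $\widehat M\circ X\to X\circ\widehat M\to\widehat M\circ X$. Their composite is induced by the endomorphism $\prod Q_{\nu_a\nu_b}(x_a+y,x_b)$ of $L_i[y]\boxtimes X$, where the product is over the pairs of distinct letters taken from the two factors. This polynomial in $y$ has leading coefficient $\pm1$. So $\widehat M\circ X$ embeds in $X\circ\widehat M$, which is coinduced from $\widehat M\boxtimes X$. Hence $\Res_{\delta,\beta}$ kills no nonzero submodule of $\widehat M\circ X$. It kills the kernel of $R_{M,X}$ by \eqref{eq:res}, so this kernel is zero.

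The snake lemma now shows that $X\star M$ is exact in both variables. Therefore $X\star B^{\circ n}$ is exact in $X$ and flat over $B^{\otimes n}$, hence flat over $B^{\otimes n}\rtimes\frakS_n$. Tensoring it with $N$ gives $X\star N$.
\end{proof}

\begin{proposition}\label{prop:leibniz}
Let $X,Y\in\calD$, and let $M,M'$ be $B$-modules.
\begin{enumerate}
\item There are natural exact sequences, compatible with $y$ and with the associativity of $\circ$,
$$0\to(X\star M)\circ Y\to(X\circ Y)\star M\to X\circ(Y\star M)\to0.$$
\item Apply $\mathrm{(a)}$ twice to $(X\circ Y)\star M\star M'$. This gives a submodule $(X\star M\star M')\circ Y$, a quotient $X\circ(Y\star M\star M')$, and a middle layer with submodule $(X\star M)\circ(Y\star M')$ and quotient $(X\star M')\circ(Y\star M)$. The symmetry $s$ which exchanges $M,M'$ induces $s\circ1$ and $1\circ s$ on the outer layers. It induces the identity from the submodule of the middle layer of its source to the quotient of the middle layer of its target.
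\end{enumerate}
\end{proposition}

\begin{proof}
The Mackey filtration of $\Res_{\delta,\delta}(\widehat M'\circ\widehat M)$ has the submodule $\widehat M'\boxtimes\widehat M$ and the quotient $\widehat M\boxtimes\widehat M'$. So $s$ induces a natural endomorphism of $\widehat M\boxtimes\widehat M'$ of degree 0. This is a scalar $\kappa$, independent of $M,M'$. In other words,
\begin{equation}\label{eq:kappa}
s(m\otimes m')\in\kappa\,\tau_w(m'\otimes m)+\widehat M'\boxtimes\widehat M.
\end{equation}
If $\kappa=0$, then $s$ commutes with $y_1$, which contradicts $sy_1=y_2s$. So $\kappa\neq0$. We multiply $R_{M,X}$ by $\kappa^n$ for $X\in\calD_{v+n\delta}$, which preserves multiplicativity.

Part (a) is the exact sequence of cokernels attached to the factorization $R_{M,X\circ Y}=(1\circ R_{M,Y})(R_{M,X}\circ1)$. In (b), the claim on the quotient is clear. The claim on the submodule is the naturality of $R_{M\circ M',Y}$. For the last claim, consider
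$$(1\circ s)(R_{M,Y}\circ1):\widehat M\circ Y\circ\widehat M'\to Y\circ\widehat M'\circ\widehat M.$$
The contribution of the second term of \eqref{eq:kappa} lies in the image of $R_{M',Y}\circ1$, so it vanishes in $(Y\star M')\circ\widehat M$. The first term gives the rescaled map $R_{M,Y\star M'}$, as required.
\end{proof}

Let $F_a\subset(X\circ Y)\star M^{\circ n}$ be the sum of the $\frakS_n$-translates of the image of $X\circ\widehat M^{\circ(n-a)}\circ Y\circ\widehat M^{\circ a}$. Iterating the proposition, we get
\begin{equation}\label{eq:layers}
F_a/F_{a-1}=\mathrm{Ind}_{\frakS_{n-a}\times\frakS_a}^{\frakS_n}\big((X\star M^{\circ(n-a)})\circ(Y\star M^{\circ a})\big).
\end{equation}

\subsection{The rank one case}
Set $e_i=\Delta(\alpha_i)$ and $e_{i,n}=e_i\star S_i^{\circ n}$.

\begin{lemma}\label{lem:rank1}
\hfill
\begin{enumerate}
\item $e_{i,n}\simeq q^{-n}\Delta(\alpha_i+n\delta)$, and $y=z$ on $e_{i,n}\star S_i$. If $j\neq i$, then $e_{i,n}\star S_j=0$.
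\item All $s_k$ act on all $e_{i,n}$ by the same sign $\epsilon_i$.
\item $u_i$ acts on $\widehat U_i$ as $-\lambda\epsilon_ic_i$, and $u_j$ acts as $0$ for $j\neq i$.
\item $e_{i,n+1}\circ e_{i,n}\simeq q^2\,e_{i,n}\circ e_{i,n+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma=\alpha_i+n\delta$. By \eqref{eq:comm} and Lemma \ref{lem:exact} we have $L(\gamma)\star S_i=q^{-1}L(\gamma+\delta)$. So $u_i$ acts injectively on $\Delta(\gamma)\star S_i$ with this cokernel, and $\Delta(\gamma)\star S_i=q^{-1}\Delta(\gamma+\delta)$. The central element $\sum_{\nu_a=0}x_a$ acts there both as $nz+y$ and as $(n+1)z$. Hence $y=z$. For $j\neq i$, the functor $\Res_{\alpha_i,\delta}$ takes both $e_i\circ\widehat S_j$ and $\widehat S_j\circ e_i$ to $e_i\boxtimes\widehat S_j$. So it kills $e_i\star S_j$. As this module is generated by its restriction, it is zero. Since $\calS$ is symmetric, (a) follows.

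Part (b) holds because $\frakS_n$ acts on $e_{i,n}$ by a character, which is determined by $s_1$.

For (c), the element $u_j$ has degree 2 and kills $\widehat S_i$. So it acts on $\widehat U_i$ as $\eta_jc_i$ for a scalar $\eta_j$. Identify the categories $\calD_{\alpha_i+n\delta}$ with the category of $\k[z]$-modules, and let $z$ now denote the endomorphism of $e_i$. By (a), the module $e_i\star U_i$ is free of rank one over $\k[z,c]/(c^2)$, where $c=c_i$. If $j\neq i$, then $u_j$ vanishes on $\calD(\alpha_i)$, so $\eta_j=0$.

Similarly $e_i\star U_i\star U_i$ is free of rank one over $\k[z,c',c'']/(c'^2,c''^2)$, where $c',c''$ are the two copies of $c_i$. The operator $s$ acts as $\epsilon_i$ times the exchange of $c'$ and $c''$. The operators $y_1,y_2$ are multiplications, and $y_1\in z+\k c'$. Thus \eqref{eq:zig} gives $y_2=z-\lambda\epsilon_ic'$ modulo $c''$. But the quotient by $c''$ is $(e_i\star U_i)\star S_i$, and on this module $y_2=u_i=z+\eta_ic'$ by (a). This proves (c).

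The tuple $(\gamma+\delta,\gamma)$ is minimal in its weight. So the two reduced monomials in (d) are simple. The map $\tau_w$ of degree $-2$ between the two monomials is nonzero modulo $z_1,z_2$. Hence it is invertible.
\end{proof}

By exactness, (a) gives an isomorphism $e_{i,n}\star M=1_iM\otimes e_{i,n+1}$ which is natural in the $B$-module $M$.

\subsection{The translation functor}
Let $\Lambda_i^k\in\calS$ be the quotient of $S_i^{\circ k}$ on which all transpositions act as $-\epsilon_i$. By \eqref{eq:layers}, the module $(X\circ Y)\star\Lambda^k_i$ has a filtration with layers
\begin{equation}\label{eq:wedge}
(X\star\Lambda_i^{k-a})\circ(Y\star\Lambda_i^a),\qquad a=0,\dots,k,
\end{equation}
the first one being a submodule. By Lemma \ref{lem:rank1}, the functor $\star\Lambda_i^k$ kills the monomials in $\calD(v)$ if $k>v_i$. By Lemma \ref{lem:gen} we deduce that
\begin{equation}\label{eq:vanish}
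\calD(v)\star\Lambda_i^k=0,\qquad k>v_i.
\end{equation}
Let $T_i$ be the endofunctor of $\calD$ equal to $\star\Lambda_i^{v_i}$ on $\calD(v)$. It is exact, and it is monoidal by \eqref{eq:wedge} and \eqref{eq:vanish}. The $T_i$ commute with each other. Set $T=\prod_iT_i^2$.

\begin{proposition}\label{prop:T}
The functors $T$ and $T_i$ are fully faithful on $\Db(\calD)$, and take simple modules to simple modules.
\end{proposition}

\begin{proof}
Use the adapted preorder with $\rho(v+n\delta)=|v|$ and $h(v+n\delta)=n+\ell(v)$, where $\ell$ is generic, positive and small. The map $\gamma\mapsto t\gamma=\gamma+2|\gamma|\delta$ is an order preserving bijection from $\Phi_>$ onto its final segment $\{h/\rho>2\}$. So it takes minimal pairs to minimal pairs. We have $Te_{i,n}=e_{i,n+2}$. Proposition \ref{prop:strat}(c) and induction on the rank give $T\Delta(\gamma)\simeq q^{-2|\gamma|}\Delta(t\gamma)$. Taking the cokernel of an injective endomorphism of degree 2 gives the same formula for $L(\gamma)$. Hence $T\Delta_\pi\simeq\Delta_{t\pi}$ and $T\nabla_\pi\simeq\nabla_{t\pi}$, up to shift.

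It follows that $T$ is injective on the Grothendieck group of finite length modules, so it is faithful. By Proposition \ref{prop:strat}(a) it preserves simple modules and is bijective on $\Ext^\bullet(\Delta_\pi,\nabla_{\pi'})$. Thus it is bijective on $\Ext^\bullet(X,Y)$ whenever $Y$ has cohomology of finite length. For general $Y$, apply this to $Y\otimes^L_{A_v}\k$ and use Nakayama's lemma.

Finally write $T=T_iT'=T'T_i$. The first equality shows that $T'$ is injective on all extension groups. The second one then gives the claims for $T_i$.
\end{proof}

We define $\calD^\infty$ as the direct limit of $\calD\xrightarrow{T}\calD\xrightarrow{T}\cdots$. It is an Abelian monoidal category on which the $T_i$ are invertible. The functor $\Db(\calD)\to\Db(\calD^\infty)$ is fully faithful. The action of $\calS$ and the Leibniz rule extend to $\calD^\infty$. The modules $e_{i,n}=T_i^ne_i$ are now defined for all $n\in\bbZ$. For $\bfi\in I^r$ and $\bfn\in\bbZ^r$ we have the monomial of \emph{shape} $\bfi$
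$$e_{\bfi,\bfn}=e_{i_1,n_1}\circ\cdots\circ e_{i_r,n_r}.$$

\subsection{The rank two case}
Let $i\sim j$, and set $u=u_i-u_j$. Let $M$ be the indecomposable $\bfZ$-module of length two with head $S_i$ and socle $qS_j$. Set $F=e_j\circ e_i$. Right multiplication by $\tau_1$ is a map $F\to e_i\circ e_j$ of degree 1. It identifies $q^{-1}e_i\circ e_j$ with a submodule $F'$ of $F[u^{-1}]$, and $uF'\subset F\subset F'$.

The module $W=F\star M$ has the submodule $qF\star S_j$, on which $y=u_j$, and the quotient $F\star S_i$, on which $y=u_i$. So $W[u^{-1}]$ is the sum of two eigenspaces of $y$. They are the localizations of these two modules.

\begin{proposition}\label{prop:rank2}
\hfill
\begin{enumerate}
\item The intersection of $W$ with the $u_i$-eigenspace is $uF'\star S_i$. The projection of $W$ to the $u_j$-eigenspace is $qF'\star S_j$.
\item $\epsilon_i=-\epsilon_j$.
\end{enumerate}
\end{proposition}

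\begin{proof}
Let $L_{ij}$, $L_{ji}$ be the one dimensional modules with words $ij$, $ji$. We have $F/uF'=L_{ji}[z]$ and $F'/F=q^{-1}L_{ij}[z]$. For $Y\in\{F,F'\}$, let $W^i$ and $W_j$ be the intersection and the projection of $Y\star M$, defined as in (a). Set
$$K_Y=(Y\star S_i)/W^i\simeq W_j/(qY\star S_j).$$
The projector is $(u_i-y)/u$, so $u$ kills $K_Y$. Moreover $K_Y=0$ if and only if this projector preserves $Y\star M$.

\step{1}{We prove that $K_Y\neq0$ for some $Y$.}

Suppose not. Then $Y\star M$ splits naturally for all projective $R_{\alpha_i+\alpha_j}$-modules $Y$, hence also for $L=L_{ij}$. By \eqref{eq:vanish}, the kernel of $L\star U_i\to L\star M$ is the image of $c_i$, which is $q^2L\star S_i$. The preimage of the summand $L\star S_i$ is thus a self-extension of $L\star S_i$ on which $c_i\neq0$. By Lemma \ref{lem:rank1}(c) we have $u\neq0$ on it. By Proposition \ref{prop:T} it is the image under $T_i=\star S_i$ of a self-extension of $L$. On such an extension $\tau_1=0$, so $u=\pm\tau_1^2=0$. This is a contradiction.

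\step{2}{We prove $\mathrm{(a)}$.}

The four modules $L_{ij}\star S_i$, $L_{ji}\star S_i$, $L_{ij}\star S_j$, $L_{ji}\star S_j$ are simple. The words of $L_i$ and $L_j$ end with $0$. So, by Lemma \ref{lem:exact}, deleting a last letter $i$ or $j$ commutes with $\star S_i$ and $\star S_j$ on characters. Hence only the first of the four modules has a word ending with $j$, and only the last one has a word ending with $i$. A composition factor of $K_Y$ occurs both in $Y\star S_i$ and in $Y\star S_j$. So it is a shift of $L_{ji}\star S_i$, and also a shift of $L_{ij}\star S_j$.

Since $T_i$ is fully faithful, the head of $F'\star S_i$ is a shift of $L_{ij}\star S_i$. Therefore $K_{F'}=0$, and $K_F$ is a nonzero quotient of $(F/uF')\star S_i=L_{ji}[z]\star S_i$. On the other hand $K_F$ embeds in $q(u^{-1}F/F)\star S_j$. Its composition factors force it into $q(F'/F)\star S_j=L_{ij}[z]\star S_j$. The modules $L_{ji}[z]\star S_i$ and $L_{ij}[z]\star S_j$ are free over $\k[z]$ and simple modulo $z$. So their nonzero submodules are the images of the powers of $z$. We conclude that
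$$K_F=L_{ji}[z]\star S_i=z^mL_{ij}[z]\star S_j\quad\text{for some }m\geqslant0.$$
In particular $L_{ji}\star S_i\simeq q^{2m}L_{ij}\star S_j$. Exchanging $i$ and $j$ shows that $m\leqslant0$. Thus $m=0$, which proves (a).

\step{3}{We prove $\mathrm{(b)}$.}

The image of $T_i$ is closed under extensions, and it contains $L_{ij}\star S_j\simeq T_iL_{ji}$. So $N\mapsto T_i^{-1}(L_{ij}\star N)$ is an exact functor from $\bfZ$-modules to $R_{\alpha_i+\alpha_j}$-modules. It takes $S_i,S_j$ to $L_{ij},L_{ji}$ and kills the other simple modules. Hence it is given by a graded homomorphism $R_{\alpha_i+\alpha_j}\to(1_i+1_j)\bfZ(1_i+1_j)$. The image of $\tau_1$ is a combination of $a_{ij}$ and $a_{ji}$. So the image of $u=\pm\tau_1^2$ is a multiple of $c_i+c_j$. By Lemma \ref{lem:rank1}(c) this image is $-\lambda(\epsilon_ic_i-\epsilon_jc_j)$.
\end{proof}

Replacing $s$ by $-s$ if necessary, we assume from now on that $\epsilon_i=\pm1$ for $i\in I_\pm$.

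\section{Coherent sheaves}

\subsection{The category $\calH$}
We view $\frakp_v$ in \eqref{eq:p} as an affine superspace with the adjoint action of $P_v$. Linear functions have degree 2. In all representations of $P_v^c$ and all equivariant sheaves, we require that the parity is given by the element of $G_v$ equal to $\pm1$ on $V_i$ for $i\in I_\pm$. Let $\Coh(v)=\Coh([\frakp_v/P_v^c])$ and $\calH(v)=\Db(\Coh(v))$.

A representation of $P_v^c$ is a $G_v^c$-equivariant module over the exterior algebra of the odd part of $\frakp_v$. So the category $\Rep(P_v^c)$ of finite dimensional representations has enough projectives. For $N$ projective, the sheaves $\calO\otimes N$ are projective generators of $\Coh(v)$. The characteristic polynomials on $\frakg_v$ make $\Coh(v)$ linear over $A_v$. Forgetting the odd functions and the odd part of $P_v$ gives a conservative functor $\For:\calH(v)\to\Db\Coh([\frakg_v/G_v^c])$.

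Let $v=v'+v''$. Let $\frakp'\subset\frakp_v$ and $P'\subset P_v$ be the stabilizers of an $I$-graded subspace $V'\subset V$ of dimension $v'$. We have $\bbG_m$-equivariant maps
$$[\frakp_{v'}/P_{v'}]\times[\frakp_{v''}/P_{v''}]\xleftarrow{\ f\ }[\frakp'/P']\xrightarrow{\ g\ }[\frakp_v/P_v],$$
where $f$ is flat and $g$ is proper. We set
$$X\circ Y=q^b\,Rg_*f^*(X\boxtimes Y),\qquad b=\sum_{i\in I_+,\ j\in I_-,\ i\sim j}v'_iv''_j.$$
Flat base change makes $\calH=\bigoplus_v\calH(v)$ a monoidal category. Note that the first factor lives on the subspace.

In $\calH(\alpha_i)$ let $\bfe_{i,n}$ be $\calO\otimes V_i^{\otimes n}$, shifted by $q^{-n}$ if $i\in I_-$. We define the monomials $\bfe_{\bfi,\bfn}$ and the reduced monomials as before. Let $\frakp_\bfi$ and $P_\bfi$ be the stabilizers of a complete flag of type $\bfi$. Then $\bfe_{\bfi,\bfn}$ is the direct image of a line bundle on $\widetilde\frakp_\bfi=P_v\times^{P_\bfi}\frakp_\bfi$. Its cohomology sheaves lie in degrees between $0$ and $\dim G_v$.

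Fix a total order on $I$ in which $I_-$ precedes $I_+$. Let $\bfi_v$ be the weakly increasing word of weight $v$, and let $\bfi_v^\op$ be its reverse. A monomial of one of these two shapes is \emph{increasing} if $n_a\leqslant n_{a+1}$ whenever $i_a=i_{a+1}$. The perverse t-structure on complexes with nilpotent support \cite{Bz}, \cite{AB} is normalized so that the structure sheaf of the nilpotent cone is perverse.

\begin{lemma}\label{lem:geom}
\hfill
\begin{enumerate}
\item $\bfe_{\bfi_v,0}=\calO\otimes_{A_v}A$.
\item $\bfe_{i,n+1}\circ\bfe_{i,n}\simeq q^2\,\bfe_{i,n}\circ\bfe_{i,n+1}$.
\item The thick subcategory generated by the increasing monomials of shape $\bfi_v^\op$ contains all monomials of this shape. It is stable under tensor product with $\Rep(P_v^c)$.
\item If $\bfe_{\bfi_v^\op,\bfn}$ is increasing, then $\RHom(\calO,\bfe_{\bfi_v^\op,\bfn})$ is zero for $\bfn\neq0$. For $\bfn=0$ it is the free $A$-module on the constant function $1$.
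\item $\For$ takes reduced monomials to perverse sheaves with nilpotent support.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\widetilde\frakg\to\frakg_v$ be the Grothendieck-Springer map. For $\bfi=\bfi_v$ the flag is stable under the whole odd part. Thus $\widetilde\frakp_\bfi=\frakp_v\times_{\frakg_v}\widetilde\frakg$, and (a) follows from the same formula for $\widetilde\frakg$.

For (b) we may assume $n=0$. Let $\mathcal V$ and $\mathcal Q$ be the tautological subbundle and quotient on $\bbP^1$. The structure sheaf of $\widetilde\frakg\subset\mathfrak{gl}_2\times\bbP^1$ has the resolution $q^2\mathcal V\otimes\mathcal Q^{-1}\to\calO$. So the direct images of $\mathcal Q$ and $\mathcal V$ are $V\otimes\calO$ and $q^2V\otimes\calO$.

For $\bfi=\bfi_v^\op$, the stabilizer $\frakp_\bfi$ is a Borel subalgebra $\frakb=\frakh\oplus\frakn$ of $\frakg_v$. So the monomials are direct images under $\iota:[\frakg_v/G_v^c]\to[\frakp_v/P_v^c]$ of the corresponding complexes on $\frakg_v$. The tensor product of an increasing monomial with $V_i$ is filtered by monomials in which one index is raised by 1. By (b) these are again isomorphic to shifts of increasing monomials. Up to determinant twists and shifts, each sheaf $N\otimes\calO_{\frakg_v}$ with $N$ simple is a summand of the tensor product of some $V_i$'s with the direct image of $\calO_{\widetilde\frakg}$. These sheaves generate $\Db\Coh([\frakg_v/G_v^c])$. Hence the subcategory in (c) is generated by the image of $\iota_*$. This proves (c).

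The complex in (d) is the weight zero part of $\Sym(\frakb^*)\otimes\Lambda(\frakn^*)\otimes\k_\bfn$. The weights of $\frakn^*$ are the $\varepsilon_b-\varepsilon_a$ with $a<b$ and $i_a=i_b$. So it vanishes unless, in each color, the partial sums of $\bfn$ are $\geqslant0$ and the total sum is $0$. For increasing $\bfn$ this forces $\bfn=0$, and then the weight zero part is $\k[\frakh]=A$.

Finally, $\widetilde\frakp_\bfi$ maps to $\widetilde\frakg$ with purely odd affine fibers. As a $G_v^c$-equivariant sheaf on $\widetilde\frakg$, a line bundle on $\widetilde\frakp_\bfi$ is filtered by line bundles. So $\For$ takes a reduced monomial to an iterated extension of direct images of line bundles under the Springer map. These are perverse by \cite{Bz}.
\end{proof}

\subsection{Hecke functors on $\calH$}
Consider the projective right $B$-module $\bfV=\bigoplus_iV_i\otimes1_iB$, where $V_i$ is placed in degree $0$ for $i\in I_+$ and in degree $-1$ for $i\in I_-$. Its endomorphism superalgebra is $\frakp_v$. Let $\frakS_n$ act on $\bfV^{\otimes n}$ with the sign rule. We get an exact symmetric monoidal functor
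$$\ev_v:\calS\to\Rep(P_v^c),\qquad N\mapsto\bfV^{\otimes n}\otimes_{B^{\otimes n}\rtimes\frakS_n}N.$$

\begin{lemma}\label{lem:action}
The action of $\calS$ on $\calD^\infty(v)$ factors through $\ev_v$ and an exact action of $\Rep(P_v^c)$.
\end{lemma}

\begin{proof}
The module $\bfV^{\otimes n}$ is projective over $B^{\otimes n}\rtimes\frakS_n$. Its endomorphism algebra $(\frakp_v^{\otimes n})^{\frakS_n}$ is dual to the coalgebra $\Sym^n(\frakp_v^*)$. So $\ev_v$ is a Serre quotient functor onto the category of polynomial representations. By Schur-Weyl duality, the simple objects in its kernel are summands of products $\Lambda_i^{v_i+1}\circ N$. They act as zero by \eqref{eq:vanish}. Thus the polynomial representations act on $\calD(v)$. The functor $T$ is the action of a shift of the even character $\prod_i\det(V_i)^2$. Inverting this character gives all of $\Rep(P_v^c)$.
\end{proof}

On $\calH(v)$ we set $X\star N=X\otimes\ev_v(N)$. For a $B$-module $M$, the tautological point of $\frakp_v$ gives an endomorphism $y$ of $X\star M$. On $[\frakp'/P']$ the bundle $\ev_v(M)$ has the $y$-stable subbundle $\ev_{v'}(M)$, with quotient $\ev_{v''}(M)$. By the projection formula, Proposition \ref{prop:leibniz} and \eqref{eq:wedge} hold in $\calH$, with triangles in place of exact sequences. We also have $\bfe_{i,n}\star M=1_iM\otimes\bfe_{i,n+1}$, with $y=z$, and the $s_k$ act on $\bfe_{i,n}$ by $\epsilon_i$.

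\begin{lemma}\label{lem:rank2H}
Let $i\in I_+$, $j\in I_-$ be adjacent. Proposition $\ref{prop:rank2}\mathrm{(a)}$ holds for the inclusion of $F=\bfe_{j,0}\circ\bfe_{i,0}=\calO$ in $F'=q^{-1}\bfe_{i,0}\circ\bfe_{j,0}$ given by pullback of functions.
\end{lemma}

\begin{proof}
We have $F=A[\psi]$ and $F'=A[\theta]$, where $\psi,\theta$ are odd coordinates on $\frakp_v$ and $P_v$, normalized so that $\psi=u\theta$. The module $W=F\otimes V$ has a basis $w_i,w_j$ with $yw_j=u_jw_j$ and $yw_i=u_iw_i+\psi w_j$. The eigenvectors are $w_j$ and $w_i+\theta w_j$. So the projection of $W$ to the $u_j$-eigenspace is $(F+F\theta)w_j=F'w_j$. The vector $f(w_i+\theta w_j)$ lies in $W$ if and only if $f$ and $f\theta$ lie in $F$. This means that $f\in uF'$.
\end{proof}

\section{The equivalence of monoidal categories}

\subsection{The generic functor}
Let $d=\prod_{a\neq b}(z_a-z_b)\in A_v$, where the product runs over pairs of all colors. A superscript $\gen$ means that $d$ is inverted. A module is \emph{torsion free} if $d$ acts injectively on it. The polar parts of the $\chi_i$ vanish on monomials, so their coefficients act nilpotently on $\calD(v)$. Hence $\circ$ is defined on generic objects. So are $\star$ and $T$.

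Where $d\neq0$, all eigenvalues are distinct. There $[\frakp_v/P_v]$ is the quotient of an open subset of $\frakh$ by the normalizer of the diagonal torus $H$. The sheaf $\bfe^\gen_{\bfi,\bfn}$ is induced from the $H$-equivariant module $A[d^{-1}]\otimes\k_\bfn$. Permuting the eigenvalues gives isomorphisms
$$\sigma_a:\bfe^\gen_{\bfi,0}\to\bfe^\gen_{s_a\bfi,0}.$$
We define $\sigma_a:e^\gen_{\bfi,0}\to e^\gen_{s_a\bfi,0}$ as follows. If $i_a<i_{a+1}$, it is right multiplication by $\tau_a$. If $i_a>i_{a+1}$, it is the inverse of that map. If $i_a=i_{a+1}$, it is the transposition in the nil-Hecke algebra. On both sides the $\sigma_a$ permute the variables $z_b$ and satisfy the relations of $\frakS_r$. For the quiver-Hecke algebra this is read off from the polynomial representation. The degrees on the two sides agree because of the factor $q^b$.

\begin{proposition}\label{prop:generic}
There is a right exact monoidal functor
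$$\Theta^\gen:\bigoplus_v\Coh(v)^\gen\to\bigoplus_v\calD^\infty(v)^\gen$$
which takes $\bfe_{i,n}$ to $e_{i,n}$ and preserves the $z_a$ and the $\sigma_a$. It commutes with the actions of $\Rep(P^c_v)$, with $y$, and with the Leibniz sequences.
\end{proposition}

\begin{proof}
The first two paragraphs apply to both sides, and all objects are generic. The Leibniz filtration of $e_{\bfi,\bfn}\star M$ is split by the eigenspaces of $y$, so that
\begin{equation}\label{eq:split}
e_{\bfi,\bfn}\star M=\bigoplus_a1_{i_a}M\otimes e_{\bfi,\bfn+\varepsilon_a},
\end{equation}
with $y=z_a$ on the $a$-th summand. By Proposition \ref{prop:leibniz}(b), the symmetry $s$ maps the summand $(a,b)$ of $e_{\bfi,\bfn}\star M\star M'$ to the summand $(b,a)$ of $e_{\bfi,\bfn}\star M'\star M$. It does so by the flip if $a\neq b$, and by $\epsilon_{i_a}$ times the flip if $a=b$.

Let $\bfn\in\bbN^r$. Choose a sequence $a_1,\dots,a_n$ in which $a$ occurs $n_a$ times. By \eqref{eq:split}, the monomial $e_{\bfi,\bfn}$ is the joint eigenspace $y_k=z_{a_k}$ in $e_{\bfi,0}\star S_{i_{a_1}}\star\cdots\star S_{i_{a_n}}$. Restricting $\sigma_a\star1$ to it gives an isomorphism $\sigma_a:e_{\bfi,\bfn}\to e_{s_a\bfi,s_a\bfn}$. This does not depend on the sequence, because $\sigma_a\star1$ commutes with $\frakS_n$. These maps satisfy the relations of $\frakS_r$ and permute the $z_b$. By naturality of the Leibniz sequences, $\sigma_a$ is the product of identities with the map $\sigma_1$ for the factors $a,a+1$. By construction, $\sigma_a\star M$ is the sum of the maps $1\otimes\sigma_a$ on the summands of \eqref{eq:split}.

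On the coherent side, $\Hom(\bfe^\gen_{\bfi,\bfn},\bfe^\gen_{\bfi',\bfn'})$ is free over $A[d^{-1}]$ on the $\sigma_w$ such that $w(\bfi,\bfn)=(\bfi',\bfn')$. So the assignment $\bfe_{\bfi,\bfn}\mapsto e_{\bfi,\bfn}$, $z_a\mapsto z_a$, $\sigma_a\mapsto\sigma_a$ defines a monoidal functor on the monomials with $\bfn\geqslant0$. It commutes with $\star M$, $y$, $s$ and the Leibniz sequences, since these are given by the same formulas on both sides. Extend it to a right exact functor. Each object of $\calS$ has a presentation by products of $B$-modules, and the maps between such products are generated by $s$ and by maps of $B$-modules. Hence the functor commutes with $\calS$. In particular it commutes with the monoidal functor $T$, so it extends to all $\bfn\in\bbZ^r$. These monomials are projective generators of $\Coh(v)^\gen$.
\end{proof}

\subsection{The functor $\Theta$}
The endomorphism ring of $e_{\bfi_v,0}$ contains the nil-Hecke algebra $\End_{A_v}(A)$. Let $O$ be the summand of $\frakS_v$-invariants. Then
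\begin{equation}\label{eq:O}
e_{\bfi_v,0}=O\otimes_{A_v}A,\qquad O^\gen=\Theta^\gen(\calO^\gen).
\end{equation}
For $N\in\Rep(P_v^c)$ the module $O\star N$ is torsion free. Its generic fiber is the image of $\calO\otimes N$ under $\Theta^\gen$.

\begin{lemma}\label{lem:regular}
$\Theta^\gen$ maps $\Hom(\calO\otimes N,\calO\otimes N')$ into $\Hom(O\star N,O\star N')$.
\end{lemma}

\begin{proof}
Call a morphism \emph{regular} if its image lies in $\Hom(O\star N,O\star N')$. Morphisms of representations are regular. Regular morphisms are stable under composition and under tensor product with a representation. By duality in $\Rep(P_v^c)$ we may therefore assume that $N'$ is trivial. If $N_1\to N$ is onto, then so is $O\star N_1\to O\star N$. Hence a map $\calO\otimes N\to\calO$ is regular as soon as its composite with $\calO\otimes N_1\to\calO\otimes N$ is regular.

The representation $V$ is $\ev_v(M)$ for the indecomposable $B$-module $M$ of dimension $(1,\dots,1)$. The endomorphism $y$ of $\calO\otimes V$ is regular. So is the map $\calO\otimes V\otimes V^*\to\calO$ given by its matrix coefficients. Now $(V\otimes V^*)^{\otimes m}$ maps onto $\Sym^m(\frakp_v^*)$. So the multiplication $\calO\otimes\Sym^m(\frakp_v^*)\to\calO$ is regular. Every map $\calO\otimes N\to\calO$ is a sum of composites of these multiplications with morphisms of representations $N\to\Sym^m(\frakp_v^*)$.
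\end{proof}

We get an additive functor $\calO\otimes N\mapsto O\star N$. Applying it to projective resolutions defines a right t-exact functor
$$\Theta:\mathrm D^-(\Coh(v))\to\mathrm D^-(\calD^\infty(v)).$$
It is $A_v$-linear and commutes with $\Rep(P^c_v)$. Since the action is exact, $\Theta(\calO\otimes N)=O\star N$ for all $N$. If $X^\gen$ is a vector bundle, then it is projective, so $(\Theta X)^\gen=\Theta^\gen(X^\gen)$.

\subsection{The images of the monomials}
A \emph{pair} consists of an object $X\in\calH(v)$ such that $X^\gen$ is a vector bundle, and a torsion free module $X'\in\calD^\infty(v)$ with an identification $X'^{\,\gen}=\Theta^\gen(X^\gen)$. We denote it by $X$. An \emph{exact sequence of pairs} is a triangle in $\calH(v)$ and a short exact sequence in $\calD^\infty(v)$ which correspond generically. By Proposition \ref{prop:generic}, the monomials are pairs, and so is every expression built from them with $\circ$ and $\star$. The Leibniz sequences and the filtrations \eqref{eq:wedge} give exact sequences of pairs.

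A pair is \emph{good} if $\Theta X$ is a torsion free module which equals $X'$ inside their common generic fiber. It is \emph{fair} if $\Theta X$ is a torsion free module with the same class as $X'$ in the Grothendieck group. Fairness depends only on the isomorphism classes of $X$ and $X'$. If $X$ is good, then so is $X\star N$.

\begin{lemma}\label{lem:pairs}
Let $X_1\to X_2\to X_3$ be an exact sequence of pairs.
\begin{enumerate}
\item If $X_1$ and $X_3$ are fair, then so is $X_2$.
\item If $X_2$ is good and one of $X_1,X_3$ is fair, then both are good.
\item Suppose that a good pair has a nonempty finite filtration whose $k$-th layer is isomorphic, on each side, to $q^{m_k}X$ for one pair $X$. Then $X$ is fair.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is clear. If $X_1$ is fair, then $\Theta X_1\subset X_2'\cap X_1'^{\,\gen}=X_1'$. The two modules have the same class, so they are equal. Then $\Theta X_3=X_2'/X_1'=X_3'$. If $X_3$ is fair, then $X_3'\subset\Theta X_3$, because $X_3'$ is the image of $X_2'$. Again they are equal, and $\Theta X_1$ is the kernel $X_1'$. This proves (b).

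In (c), the highest nonzero cohomology of $\Theta X$ survives in any iterated extension of shifts of $\Theta X$. So $\Theta X$ lies in degrees $\leqslant0$. To conclude we need a lower bound for $\Theta X$. We use (c) only for monomials of shape $\bfi_v$, and we prove it in this case. Such a monomial is pulled back from $[\frakg_v/G_v^c]$, so it is a bounded complex of sheaves $\calO\otimes N$, and $\Theta X$ is bounded. Its lowest nonzero cohomology then survives as well. So $\Theta X$ is a module, and a shift of it embeds in a torsion free module. The classes of $\Theta X$ and $X'$ agree after multiplication by $\sum_kq^{m_k}$. The Grothendieck group has no $\bbZ[q^{\pm1}]$-torsion, so they agree.
\end{proof}

By (a) and (b), if a good pair is filtered by fair pairs, then all its layers are good.

\begin{proposition}\label{prop:good}
All monomials are good.
\end{proposition}

\begin{proof}
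The monomial $e_{\bfi_v,0}$ is good by \eqref{eq:O} and Lemma \ref{lem:geom}(a). In Steps 1 and 2 we treat the shape $\bfi_v$, one color at a time. Fix $i$, and fix the indices of the other colors. Assume that the monomial is good when the $r=v_i$ indices of color $i$ are zero. The functors $\star\Lambda_i^k$ do not affect the other colors. So we drop these colors, and the letter $i$, from the notation.

\step{1}{We prove that $e_\mu$ is good if $0\leqslant\mu_1\leqslant\cdots\leqslant\mu_r$.}

We use induction on $\sum\mu_a$, and then on the dominance order of the partition with parts $\mu_a$. Let $\mu\neq0$, and let $k$ be the number of its largest entries. Subtracting 1 from them gives an increasing sequence $\nu$. Write $e_\nu=X\circ e_m^{\circ p}$, where $m$ is the largest entry of $\nu$ and $p\geqslant k$ is its multiplicity.

The pair $e_\nu\star\Lambda^k$ is good. It is filtered by the monomials obtained by raising $k$ distinct entries of $\nu$ by 1. By Lemmas \ref{lem:rank1}(d) and \ref{lem:geom}(b), each of them is isomorphic on both sides to the same shift of an increasing monomial $e_{\mu'}$. We have $\mu'=\mu$ if all raised entries are among the last $p$, and $\mu'<\mu$ otherwise. The layers of the second kind filter the kernel of the map onto $X\circ(e_m^{\circ p}\star\Lambda^k)$. So this kernel is fair, and the quotient is good. By Lemma \ref{lem:pairs}(c) the monomial $e_\mu$ is fair. It is the last layer of the quotient, so it is good.

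\step{2}{We prove that $e_\mu$ is good for all $\mu\in\bbZ^r$.}

Call a pair $X$ of rank $k\leqslant r$ \emph{tame} if $X\circ e_{m_1}\circ\cdots\circ e_{m_{r-k}}$ is good whenever $m_1$ and all $m_{a+1}-m_a$ are large enough. We use three properties.
\begin{itemize}[leftmargin=8mm]
\item If the last two terms of an exact sequence are tame, then so is the first.
\item If $X$ is tame, then so is $X\star\Lambda^l$. Indeed, apply $\star\Lambda^l$ to the product above. By induction on $l$, all layers \eqref{eq:wedge} but the first are fair. So the first is good.
\item If $X\star\Lambda^k$ is tame, then so is $X$. For this, apply $T_i^{-1}$.
\end{itemize}
We prove by induction on $k$ that all monomials of rank $k$ are tame. The case $k=0$ is Step 1, and the case $k=r$ is our goal. Let $X$ be a tame monomial of rank $k-1$. Then $X\circ e_m$ is tame for all $m\geqslant m_0$, for some $m_0$. Consider the exact sequences of pairs
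$$(X\star\Lambda^l)\circ e_m\to(X\circ e_m)\star\Lambda^l\to(X\star\Lambda^{l-1})\circ e_{m+1}.$$
By induction on $l$, the first term is tame for all $m\geqslant m_0$. In particular
$$(X\circ e_{m_0-1})\star\Lambda^k=(X\star\Lambda^{k-1})\circ e_{m_0}$$
is tame, hence so is $X\circ e_{m_0-1}$. By descending induction $X\circ e_m$ is tame for all $m$.

\step{3}{We treat all shapes.}

Each word is obtained from $\bfi_v$ by moves $ji\to ij$ with $j<i$. Assume that all monomials of the shape before such a move are good. If $i,j$ are not adjacent, then $\sigma_a$ is an isomorphism of pairs, and we are done. Otherwise $i\in I_+$ and $j\in I_-$. Apply powers of $T_i$ and $T_j$ to Proposition \ref{prop:rank2}(a) and Lemma \ref{lem:rank2H}. Then multiply on both sides by monomials $U,U'$. Up to shifts, we get exact sequences of pairs
\begin{equation}\label{eq:flip}
Y_{b+1}\to W_b\to Y_b,\qquad b\in\bbZ,
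\end{equation}
where, for a fixed integer $c$,
$$Y_b=U\circ e_{i,b}\circ e_{j,c-b}\circ U',\qquad
W_b=U\circ\big((e_{j,c-b-1}\circ e_{i,b})\star M\big)\circ U'.$$
The pair $W_b$ is a subquotient in the Leibniz filtration of $(U\circ e_{j,c-b-1}\circ e_{i,b}\circ U')\star M$. This is a good pair filtered by good monomials. So $W_b$ is good.

Set $h^k_b=H^k(\Theta Y_b)$. By \eqref{eq:flip}, $h^k_b\simeq h^{k+1}_{b+1}$ for $k\geqslant1$ and for $k\leqslant-2$. We have $h^k_b=0$ for $k>\dim G_v$ and all $b$, so $h^k_b=0$ for $k\geqslant1$. Then $h^0_b$ is the cokernel of $W'_{b+1}\to W'_b$, which is $Y_b'$. Next, $h_b^{-1}$ is the kernel of $Y'_{b+1}\to W'_b$, which is zero. Hence $h^k_b=0$ for all $k<0$, and $Y_b$ is good.
\end{proof}

\subsection{The monoidal equivalence}
We can now prove Theorem A.

\begin{theorem}\label{thm:main}
\hfill
\begin{enumerate}
\item $\Theta$ restricts to an equivalence $\calH\to\Db(\calD^\infty)$. It takes $\calH_+$ onto $\Db(\calD)$.
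\item $\Theta X$ is a module of finite length if and only if $\For(X)$ is perverse with nilpotent support.
\item $\Theta$ is monoidal.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\calT\subset\calH(v)$ be the thick subcategory generated by the monomials. Each projective sheaf is a summand of a sum of shifts of objects
\begin{equation}\label{eq:proj}
T^{-m}(\bfe_{\bfi_v,0}\star B^{\circ n}).
\end{equation}
So $\calT$ contains the projective sheaves.

\step{1}{We prove that $\RHom(X,Y)=\RHom(\Theta X,\Theta Y)$ for $X\in\calH(v)$ and $Y\in\calT$.}

First let $X=\calO$, and let $Y=\bfe_{\bfi_v^\op,\bfn}$ be increasing. Apply a power of $T$, so that both modules lie in $\calD$. Choose an adapted preorder with $\rho(\alpha_j)\ll\rho(\alpha_i)$ for $j<i$. Among the finitely many roots that occur, we then have $\alpha_j+a\delta>\alpha_i+b\delta$ for $j<i$. So the translate of $O$ is a summand of some $\Delta_\pi$, and the translate of $\Theta Y$ reduces modulo the $z_a$ to some $\nabla_{\pi'}$. If $\bfn\neq0$, then $\pi\neq\pi'$. Both sides vanish, by Proposition \ref{prop:strat}(a), Nakayama's lemma and Lemma \ref{lem:geom}(d).

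If $\bfn=0$, then $O$ is a projective $R_v$-module. By the basis theorem, $\Hom(O,e_{\bfi_v^\op,0})$ is free over $A$ on the inclusion $O\subset e_{\bfi_v,0}$ followed by $\tau_w$, where $w$ reverses the blocks of colors. As $\tau_w=\sigma_w$, this generator is the image of the constant function $1$.

By Lemma \ref{lem:geom}(c) and duality, the claim holds for all $X=\calO\otimes N$ and all monomials $Y$ of shape $\bfi_v^\op$. Fix $X=\calO\otimes N$, and let $C(Y)$ be the cone of the comparison map. For a monomial $Y$ it lies in degrees $\geqslant-1$. Suppose that $C$ vanishes on one shape, and make a move $ij\to ji$ with $j<i$ adjacent. By \eqref{eq:flip} we have $C(W_b)=0$. Set $Y_b^*=U\circ\bfe_{j,c-b}\circ\bfe_{i,b}\circ U'$. The Leibniz triangles $Y^*_b\to W_b\to Y^*_{b+1}$ give $C(Y_b^*)\simeq C(Y^*_{b+k})[-k]$ for all $k$, up to shift. So $C(Y_b^*)=0$. Thus $C$ vanishes on all monomials, hence on $\calT$. Taking a projective resolution gives the claim for any $X$.

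By Proposition \ref{prop:good} and Lemma \ref{lem:gen}, it follows that $\Theta:\calT\to\Db(\calD^\infty(v))$ is an equivalence. It takes $\calH_+$ onto $\Db(\calD)$. Let $\E$ be its inverse.

\step{2}{We prove that $\For\E$ takes finite length modules to perverse sheaves.}

The supports are nilpotent because $\E$ is $A_v$-linear. We may work in one $\calD_\beta$, which has finitely many simple modules up to shift. Let $k$ be maximal such that ${}^p\!H^k(\For\E L)\neq0$ for some simple $L$. Then ${}^p\!H^k\For\E$ is right exact on finite length modules. By Lemma \ref{lem:gen}, $L$ is a quotient of a reduced monomial. The functor $\E$ preserves reduced monomials, since it preserves the monomials and the $z_a$. So $k\leqslant0$ by Lemma \ref{lem:geom}(e). The dual argument gives the lower bound.

\step{3}{We prove $\mathrm{(a)}$ and $\mathrm{(b)}$.}

Let $X\in\calH(v)$, and set $\bar X=X\otimes^L_{A_v}\k$. Let $X_m\in\calT$ be the part in degrees $\geqslant-m$ of a projective resolution of $X$. The perverse and standard t-structures differ by a bounded amount. So for fixed $k$ and large $m$, replacing $X$ by $X_m$ changes neither side of
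\begin{equation}\label{eq:perv}
{}^p\!H^k(\For\bar X)\simeq\For\E\,H^k(\Theta\bar X).
\end{equation}
For $X_m$ this isomorphism follows from Step 2. Hence it holds for $X$. Thus $\Theta\bar X$ is bounded, and so is $\Theta X$ by Nakayama's lemma.

Set $Y=\E\Theta X\in\calT$. Step 1 gives a map $X\to Y$ whose cone is killed by $\Theta$. By \eqref{eq:perv} and Nakayama's lemma, the cone is zero. So $\calT=\calH(v)$, which proves (a). The complex $X$ has nilpotent support if and only if $\Theta X$ has cohomology of finite length. On these complexes $\For\E$ is t-exact and conservative. This proves (b).

\step{4}{We prove $\mathrm{(c)}$.}

Let $X,Y$ be of the form \eqref{eq:proj}, with the same $m$. The pair $X\circ Y$ is a subquotient in the Leibniz filtration of $T^{-m}(e_{\bfi,0}\star B^{\circ n})$, for suitable $\bfi$ and $n$. This is a good pair filtered by monomials. So $X\circ Y$ is good. In other words, the monoidal constraint of $\Theta^\gen$ restricts to an isomorphism
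$$\phi_{X,Y}:\Theta(X\circ Y)\to\Theta X\circ\Theta Y.$$
Taking summands defines $\phi_{X,Y}$ for all projective $X,Y$. It is natural, because the modules are torsion free and it is natural generically.

Both sides are exact bifunctors of the enhanced derived categories, and on projective sheaves they take values in the heart. So $\phi$ extends uniquely to bounded complexes of projectives. Both bifunctors are right t-exact up to a finite shift. Hence, in any given range of degrees, their values on $(X,Y)$ and on $(X_m,Y_m)$ agree for large $m$. Thus $\phi$ extends uniquely to $\calH\times\calH$.

If $X^\gen$ is a vector bundle, then a power of $d$ on $X$ factors through a projective sheaf. By naturality, the extended $\phi$ is therefore generically the constraint of $\Theta^\gen$ on all such objects. By the same uniqueness as above, it is enough to check the associativity axiom on triples of projective sheaves. There it is an equality of maps between torsion free modules, and it holds generically. The unit axiom is clear.
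\end{proof}

\section{The $SL(2)$ case}

\subsection{Perverse coherent sheaves on the nilpotent cone}
Let $\bfQ=A_1$ and $I=I_+$. After exchanging the labels $0$ and $1$, our $\calD$ is the category of \cite{SVV}, with $\Phi_>=\{\beta_n\,;\,n\in\bbN\}$. We have $\calH=\bigoplus_r\Db\Coh([\mathfrak{gl}_r/GL_r^c])$. In \cite{SVV} the weakly decreasing weights give the sheaves without higher cohomology, so the first factor of a convolution lives on the quotient. Our product is therefore their $\circ^\op$. We compose $\E$ with the monoidal autoequivalence equal to $q^{-n}$ in weight $v+n\delta$. Then $\E\Delta(\beta_n)=\bfe_n$.

The category $\Db\Coh([\frakg/G^c])_{\Lambda^+}$ is generated by the sheaves $N\otimes\calO$ with $N$ polynomial. The category $\calD^\sharp$ consists of the modules killed by the augmentation ideal $\mathfrak m$ of $A_v$ \cite[prop.~4.4.4]{SVV}. Let $\calN_r$ be the nilpotent cone, and set $\calP=\bigoplus_r\PCoh([\calN_r/GL_r^c])$. For an interval $J\subset\bbZ$, let $\calP_J$ be the Serre subcategory generated by the reduced monomials with indices in $J$.

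\begin{theorem}\label{thm:A1}
$\E$ restricts to graded monoidal equivalences
$$\Db(\calD)\to\Db\Coh([\frakg/G^c])_{\Lambda^+},\qquad
\E^\sharp:\calD^\sharp\to\calP_{[0,\infty)}=\PCoh([\calN/G^c])_{\Lambda^+}.$$
Up to shifts, $\E^\sharp$ matches the proper standard, proper costandard and simple objects with the same labels.
\end{theorem}

\begin{proof}
The category $\Db\Coh([\frakg/G^c])_{\Lambda^+}$ is monoidal \cite[\S1.1]{SVV}. It is thick, because it consists of the complexes whose minimal free resolution involves only polynomial representations. So it contains $\calH_+$. Conversely, $\calH_+$ contains $\calO\otimes V^{\otimes n}$ by Lemma \ref{lem:geom}(a) and the Leibniz rule. The first equivalence now follows from Theorem \ref{thm:main}.

Let $i:\calN_r\to\mathfrak{gl}_r$ be the embedding. For a perverse $Y$ with nilpotent support we have $i_*Li^*Y=Y\otimes^L_{A_v}\k$. Hence $i_*\,{}^p\!H^0(Li^*Y)=Y/\mathfrak mY$. So the monoidal functor $i_*$ identifies $\calP$ with the perverse sheaves killed by $\mathfrak m$. By Theorem \ref{thm:main}(b) these correspond to the objects of $\calD^\infty$ killed by $\mathfrak m$. By Proposition \ref{prop:T} and Lemma \ref{lem:gen}, $\calD^\sharp$ corresponds to $\calP_{[0,\infty)}$.

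On both sides the proper standard and costandard objects are the decreasing and the increasing reduced monomials \cite[\S\S2.4, 5.1]{SVV}. The simple objects are the heads of the former. So $\calP_{[0,\infty)}$ is the Serre subcategory whose simple objects are labelled by polynomial weights, which is $\PCoh([\calN/G^c])_{\Lambda^+}$.
\end{proof}

\subsection{Perverse coherent sheaves on the affine Grassmannian}
Fix $N\geqslant1$, and let $w=(s_0s_1)^N$. We now follow the notation of \cite[\S6.4]{SVV}. So $\calO=\k[[t]]$, the ind-scheme $\Gr$ is the reduced affine Grassmannian of $G_N=GL_N$, and $L_0=\calO^N$. Let $\calK=\PCoh([\Gr/G^c_N(\calO)])$, with its convolution $*$. This category is graded by $\frac12\bbZ$, and we extend all other gradings to $\frac12\bbZ$. We omit shifts from the notation, and identify $\calD^\sharp$ with $\calP_{[0,\infty)}$.

Let $\calC_w$ be the Serre monoidal category of finite dimensional modules generated by $L(\beta_0),\dots,L(\beta_{2N-1})$. Then $\calD^\sharp_w=\calC_w\cap\calD^\sharp$ is $\calP_{[0,2N-1]}$. It contains the two determinantial modules $C_0,C_1$ attached to $w$. Inverting them gives $\widetilde\calC_w$ and $\widetilde\calD^\sharp_w$. Set $C=C_0\circ C_1$.

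Let $\Gr_r$ be the variety of lattices $L\subset L_0$ of colength $r$. Let $\calN_r'\subset\calN_r$ be the open set of matrices with at most $N$ Jordan blocks. The action of $t$ on $(L_0/L)^*$ defines a flat surjective map
$$\psi:[\Gr_r/G_N^c(\calO)]\to[\calN'_r/GL_r^c].$$
Let $\calP_{N,\ell}\in\calK$ be the $\ell$-th power of $\det(L_0/L)$ on the point $L=tL_0$. It is invertible, and it is a product of powers of $\calP_{N,0}$ and $\calP_{N,1}$. We use the following facts.
\begin{enumerate}[label=(\arabic*)]
\item Restriction to $\calN_r'$ followed by $\psi^*$, with a determinant twist and a cohomological shift, is an exact monoidal functor $\Psi:\calP\to\calK$. It takes each $L(\beta_k)$ to a simple object. See \cite[\S4]{FF} and \cite[prop.~6.4.1]{SVV}.
\item $\Psi$ is injective on the Grothendieck group of $\calD^\sharp_w$, and $\Psi(C_i)=\calP_{N,1-i}$. See \cite{CW} and \cite[\S6.4]{SVV}. These statements depend only on the induced ring homomorphism, hence only on the images of the $L(\beta_k)$.
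\item There are maps $\mathbf r_X:C\circ X\to X\circ C$, natural and multiplicative in the finite dimensional module $X$, which are invertible for $X\in\calC_w$. They define a localization of the category of all finite dimensional modules. The functor from $\widetilde\calC_w$ to this localization is an equivalence, and the Grothendieck ring of $\widetilde\calC_w$ is a domain. See \cite[\S5]{KKOP}.
\end{enumerate}
By (1), (2) and the universal property of localization, $\Psi$ induces an exact monoidal functor $\widetilde\Psi_w:\widetilde\calD_w^\sharp\to\calK$.

\begin{theorem}\label{thm:satake}
The functor $\widetilde\Psi_w$ is an equivalence.
\end{theorem}

\begin{proof}
\hfill
\step{1}{We prove that $\widetilde\Psi_w$ is fully faithful.}

We may replace $G_N(\calO)$ by $G_N(\calO/t^m)$ with $m$ large. Over a local ring, two surjections from a free module of finite rank onto the same module differ by an automorphism. Hence $\psi$ is a gerbe. Its relative inertia group at $L$ is
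\begin{equation}\label{eq:inertia}
\{g\,;\,(g-1)L_0\subset L\}.
\end{equation}
So $\psi^*$ does not change the global sections of a quasi-coherent sheaf. For perverse $X,Y$, the complex $R\mathcal{H}om(X,Y)$ lies in degrees $\geqslant0$ \cite{AB}. Thus $\Hom(X,Y)$ is the space of global sections of its $H^0$. Therefore $\psi^*$ is fully faithful on perverse sheaves.

So is the direct image under a closed embedding $i$, because the cone of $Li^*i_*X\to X$ lies in perverse degrees $\leqslant-2$. By (2), no simple object of $\calD_w^\sharp$ is supported outside $\calN_r'$. So the objects of $\calD_w^\sharp$ are the minimal extensions of their restrictions to $\calN'_r$, and restriction is fully faithful on them \cite[\S4]{AB}. Hence $\Psi$ is fully faithful on $\calD_w^\sharp$. The morphism spaces in $\widetilde\calD^\sharp_w$ are direct limits of morphism spaces in $\calD^\sharp_w$, and the claim follows.

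\step{2}{We prove that for $Y\in\calK$ and $a$ large, $Y*\calP_{N,0}^{*a}$ lies in the image of $\Psi$.}

Right convolution with $\calP_{N,0}$ is the direct image under $L\mapsto tL$. So we may assume that $Y$ is a perverse sheaf on $[\Gr_r/G_N^c(\calO/t^m)]$, for some $r$ and $m$. Let $a\geqslant m$ and $r'=r+aN$. The closed substack $[t^a\Gr_r/G_N^c(\calO)]$ of $[\Gr_{r'}/G^c_N(\calO)]$ is a gerbe over a closed substack $i:\mathcal Z\to[\calN'_{r'}/GL^c_{r'}]$. Since $t^aL\subset t^mL_0$, its inertia groups \eqref{eq:inertia} map trivially to $G_N(\calO/t^m)$. So the flat map
$$[t^a\Gr_r/G_N^c(\calO)]\to[\Gr_r/G^c_N(\calO/t^m)],\qquad t^aL\mapsto L,$$
factors through a flat map $\varphi$ defined on $\mathcal Z$. By base change, $Y*\calP_{N,0}^{*a}=\psi^*i_*\varphi^*Y$. The normalized functor $\psi^*$ is t-exact and conservative. So $i_*\varphi^*Y$ is perverse, up to this normalization. Any perverse extension of it to $\calN_{r'}$ gives the required object.

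\step{3}{Let $X\in\calD^\sharp$. We prove that for $a$ large there is an object of $\calD_w^\sharp$ which is isomorphic over $\calN'$ both to $C^{\circ a}\circ X$ and to $X\circ C^{\circ a}$.}

Let $X_a\in\calD^\sharp$ be the image of the iterated map $\mathbf r^a_X:C^{\circ a}\circ X\to X\circ C^{\circ a}$. This map represents the identity of $X$ in the localization. By (3), this identity factors through an object of $\widetilde\calC_w$. So $\mathbf r^a_X$ factors through an object of $\calC_w$ for $a$ large, and then $X_a\in\calD_w^\sharp$. It remains to prove that $\Psi(\mathbf r_X)$ is invertible.

We first check that no $L(\beta_k)$ vanishes in the localization. This is clear for $k=0,1$. For $k\geqslant2$, the simple object $L(\beta_{k-1})^{\circ2}$ is the structure sheaf of $\calN_2$ twisted by $\det^{k-1}$. It agrees with $L(\beta_k)\circ L(\beta_{k-2})$ on the regular orbit, so it is a composition factor of this product. If $L(\beta_k)$ vanished, then so would $L(\beta_{k-1})^{\circ2}$, and hence $L(\beta_{k-1})$ by (3). We conclude by induction.

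Thus for $X=L(\beta_k)$ we have $X_a\neq0$, and $\Psi(X_a)\neq0$ for $a$ large by (2). So $\Psi(\mathbf r^a_X)$ is a nonzero map between simple objects. It is therefore invertible, and so is $\Psi(\mathbf r_X)$. By multiplicativity the same holds for all reduced monomials. The source and the target of $\Psi(\mathbf r_X)$ are exact in $X$ and have the same length. So invertibility passes to subobjects, quotients and extensions. Hence it holds on all of $\calD^\sharp$.

\step{4}{We prove that $\widetilde\Psi_w$ is essentially surjective.}

The essential image is stable under convolution with the $\calP_{N,\ell}$ and their inverses. By Step 2, it is enough to prove that it contains $\Psi(X)$ for all $X\in\calP$. We have $X\in\calP_{[-k,\infty)}$ for some $k\geqslant0$.

The twist by the determinant is a monoidal autoequivalence of $\calP$ which raises all indices by 1. The duality $V\mapsto V^*$ is an autoequivalence which reverses products and changes the sign of all indices. Both preserve the open sets $\calN'_r$. By (2) and Step 1, the $C_i$ are powers of the determinant on the point $0\in\calN_N$. So their twists and duals are of the same form, and $\Psi$ takes them to objects $\calP_{N,\ell}$.

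Apply a twist of Step 3. Up to these invertible objects, it replaces $\Psi(X)$ by $\Psi(X')$ with
$$X'\in\calP_{[-k,2N-1-k]}\subset\calP_{(-\infty,2N-1]}.$$
Now apply the image of Step 3 under the symmetry $n\mapsto2N-1-n$ of the indices. It replaces $\Psi(X')$ by $\Psi(X'')$ with $X''\in\calP_{[0,2N-1]}=\calD_w^\sharp$.
\end{proof}

\end{document}
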